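\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\begin{center}
{\Large\bf Potentials and distances of K\"ahler metrics\\[2pt]
with Ricci curvature bounded below}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that under a lower bound on the Ricci curvature, a uniform estimate
for K\"ahler potentials implies a uniform estimate for distances, with constants
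depending only on the dimension. No background metric, diameter bound or volume
non-collapsing is needed. The main tool is a complex Hessian comparison theorem
which uses only the Ricci curvature: Lipschitz functions can be approximated by
quasi-plurisubharmonic functions at the same rate as in $\C^n$. It follows that
the collapsing solutions in Tian's conjecture, when their Ricci curvature is
bounded below, converge in the Gromov--Hausdorff sense to a space homeomorphic to
the base. This includes the finite time collapse of the La Nave--Tian continuity
method.
\end{abstract}

\tableofcontents

\section{Introduction}
Yau's solution of the Calabi conjecture \cite{Yau} starts from a uniform bound
for a K\"ahler potential and ends with a Riemannian metric. The first step
survives when the equation degenerates. Ko{\l}odziej \cite{Kol} obtained it by
pluripotential methods, and Demailly and Pali \cite{De-Pa} showed that it
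persists when the total volume tends to zero. Their result answered a conjecture
of Tian, which was also proved by Eyssidieux--Guedj--Zeriahi \cite{E-G-Z}.
Throughout the paper, manifolds are compact and connected.

\begin{theorem}[Demailly--Pali]\label{DP}
Let $(X,\omega_X)$ be a K\"ahler manifold of dimension $n$ and let
$\pi:X\to Y$ be a holomorphic surjection onto a compact irreducible K\"ahler
space $(Y,\omega_Y)$. Put
\[
\theta_t:=\pi^*\omega_Y+t\,\omega_X,\qquad V_t:=\int_X\theta_t^n .
\]
If the probability density $f$ stays in a bounded subset of
$L\log^{n+\delta}L$, $\delta>0$, then the solutions of
$(\theta_t+\ddb\varphi_t)^n=V_t\,f\,\omega_X^n$ have oscillation bounded
independently of $f$ and of $t\in(0,1)$.
\end{theorem}

The purpose of such an estimate is geometric: one wants to know that the
metrics collapse onto $Y$. In general, however, potentials do not control
distances. The continuous subharmonic function $1/\log(-\log|z|)$ defines a
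metric for which the origin is infinitely far away. The known ways of passing
from potentials to distances use a fixed background geometry, together with a
quantitative modulus of continuity \cite{Li,G-G-Z,G-S-S2}, a bound on the volume
form \cite{G-P-S-S,G-S-S1}, or the structure of a particular limit
\cite{S-T-Z,Sze,L-T-Z}.

We show that a lower bound on the Ricci curvature is enough.

\begin{theorem}\label{main}
For every $n$ there is a constant $C=C(n)$ with the following property.
Let $(Z,\omega)$ and $(X,\omega')$ be K\"ahler manifolds of dimension at most
$n$, with $\Ric(\omega)\ge-\omega$ and $\Ric(\omega')\ge-\omega'$. Let
$f:Z\to X$ be holomorphic, and let $\varphi\in C^\infty(Z)$ satisfy
\begin{equation}\label{dom}
f^*\omega'\le\omega+\ddb\varphi .
\end{equation}
For $x,y\in Z$ write $d=d_\omega(x,y)$ and $d'=d_{\omega'}(f(x),f(y))$.

\smallskip\noindent{\bf (A)} If $\Osc\varphi\le\varepsilon\le1$, then
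$d'\le d+C\varepsilon^{1/4}(1+d)$.

\smallskip\noindent{\bf (B)} Suppose that
$|\varphi(p)-\varphi(q)|\le m(d_\omega(p,q))$ for all $p,q$, where $m\ge0$ is
concave and non-decreasing. Then $d'\le C\big(d+m(d)^{1/2}+m(d)\big)$ whenever
$d\le1$.

\smallskip\noindent{\bf (C)} If $Z=X$, $\omega'=\omega+\ddb\varphi$ and
$\Osc\varphi\le\varepsilon\le1$, then
\[
|d_{\omega'}-d_\omega|\le C\varepsilon^{1/4}(1+d_\omega)
\quad\text{on all of }X\times X .
\]
Moreover the normalized volume measures $\mu,\mu'$ satisfy
$|\int F\,d\mu'-\int F\,d\mu|\le C\varepsilon^{1/2}$ for every function $F$ which
is $1$-Lipschitz for $\omega$.
\end{theorem}

Thus the metric measure space depends in a uniformly H\"older continuous way on
the potential, over all K\"ahler manifolds of a given dimension and however
collapsed they are. Statement (A) is a kind of Schwarz lemma, in which the
curvature of the target is bounded from below.

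The difficulty is to control \emph{every} pair of points. This is done by the
next theorem.

\begin{theorem}\label{hess}
Let $(X,\omega)$ be a K\"ahler manifold of dimension $n$ with
$\Ric(\omega)\ge-K\omega$, $K\ge0$. For every $1$-Lipschitz function $F$ and
every $r>0$ with $Kr^2\le1$, there is a smooth function $F_r$ such that
\[
|F_r-F|\le C\,r,\qquad \ddb F_r\ge-\frac Cr\,\omega ,
\]
where $C$ depends only on $n$.
\end{theorem}

With a lower bound on the bisectional curvature, this would follow from the
complex Hessian comparison for the distance function (see \cite{Lot}). Under a
Ricci bound, comparison geometry controls only the trace of that Hessian.
Theorem \ref{hess} says that the whole complex Hessian is controlled at scale
$r$, once an error of size $r$ is allowed.

We can now give the metric form of Theorem \ref{DP}.

\begin{theorem}\label{collapse}
In the setting of Theorem \ref{DP}, assume that $Y$ is normal and that the fibers
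of $\pi$ are connected. Let $\lambda\ge0$, and let
$\omega_t=\theta_t+\ddb\varphi_t$ be smooth K\"ahler metrics such that
\begin{equation}\label{MA}
\omega_t^n=V_t\,e^{\lambda\varphi_t}f_t\,\omega_X^n,
\qquad \Ric(\omega_t)\ge-K(\omega_t+\pi^*\omega_Y),
\end{equation}
with $\sup\varphi_t=0$ if $\lambda=0$. Assume that the probability densities
$f_t$ are bounded in $L\log^{n+\delta}L$ and converge in $L^1$ as $t\to0$.

Then $\varphi_t$ converges uniformly on $X$. There is a distance $d$ on $Y$,
inducing the usual topology, such that $d_{\omega_t}(x,y)\to d(\pi(x),\pi(y))$
uniformly on $X\times X$. In particular $(X,\omega_t)$ converges to $(Y,d)$ in
the Gromov--Hausdorff sense.
\end{theorem}

The curvature condition in \eqref{MA} holds whenever $f_t\,\omega_X^n$ is a fixed
smooth volume form $\Omega$ with $\Ric(\Omega)\ge-A\pi^*\omega_Y$. The main
example is the continuity method
\begin{equation}\label{LT}
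\omega(t)=\omega_0-t\Ric(\omega(t)),\qquad 0\le t<T,
\end{equation}
of La Nave and Tian \cite{La-Ti}, where $T$ is the maximal existence time. They
conjectured that its Gromov--Hausdorff limit exists and is the variety attached
to the limiting class.

\begin{corollary}\label{corLT}
Put $\alpha=[\omega_0]-2\pi T c_1(X)$ if $T<\infty$, and
$\alpha=-2\pi c_1(X)$ if $T=\infty$. Suppose that $\alpha$ is the pull-back of a
K\"ahler class by a surjection $X\to Y$ with connected fibers onto a normal
compact K\"ahler space. Then as $t\to T$, the spaces $(X,\omega(t))$ if
$T<\infty$, and $(X,\omega(t)/t)$ if $T=\infty$, converge in the
Gromov--Hausdorff sense to a metric space homeomorphic to $Y$.
\end{corollary}

If $X$ is projective, $[\omega_0]/2\pi$ is rational and $T<\infty$, the
hypothesis always holds, by the rationality and base point free theorems.
Appendix B says which cases of the corollary were known.

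A general nef class need not come from a fibration. On Calabi--Yau manifolds we
can still read the metric limit from the currents. If $c_1(X)=0$ in real
cohomology, all Ricci-flat K\"ahler metrics on $X$ have the same normalized volume
measure $\mu$. For a nef class $\alpha$, let $w(\alpha)$ be the supremum of
$\|u\|_{L^1(\mu)}$ over the functions $u$ of mean zero such that $\ddb u$ is the
difference of two closed positive currents in $\alpha$.

\begin{theorem}\label{nef}
Let $X$ be a K\"ahler manifold of dimension $n$ with $c_1(X)=0$ and let $\alpha$
be a nef class. Let $\kappa_j$ be K\"ahler forms tending uniformly to $0$, and let
$\omega_j\in\alpha+[\kappa_j]$ be Ricci-flat.

\smallskip\noindent{\bf (A)} Every Ricci-flat K\"ahler metric $\omega$ on $X$
satisfies
\[
C^{-1}w([\omega])\le\diam(X,\omega)^2\le C\,w([\omega]),\qquad C=C(n).
\]
The spaces $(X,\omega_j)$ collapse to a point if and only if $\alpha$ contains
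only one closed positive current.

\smallskip\noindent{\bf (B)} If $\omega_j$ converges weakly to a current $\Theta$,
then $(X,\omega_j,\mu)$ converges in the measured Gromov--Hausdorff sense, and the
limit depends only on $\Theta$.
\end{theorem}

The proof of Theorem \ref{hess} uses two Monge--Amp\`ere equations. The first
gives a quasi-plurisubharmonic function which is close to $F$ on average, but may
drop far below $F$ on thin sets. This function is then used as the datum of a
second equation. Because the datum is quasi-plurisubharmonic, the solution again
has Ricci curvature bounded below. The Bochner formula then shows that it is
uniformly close to the solution of the linearized equation, which does not see
thin sets.

\section{General estimates under a Ricci lower bound}
For $\omega=i\,g_{j\bar k}dz^j\wedge d\bar z^k$ we set
$\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and
$|\nabla F|^2=g^{j\bar k}F_jF_{\bar k}$. We normalize the associated Riemannian
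metric by a universal factor so that $\Delta$ is its Laplace--Beltrami operator,
and we write $d_\omega$ for its distance. Then $|\nabla F|\le1$ if and only if
$i\partial F\wedge\bar\partial F\le\omega$. The inequality
$\Ric(\omega)\ge-k\omega$ says that the Riemannian Ricci curvature is at least
$-k/2$. Volumes are computed with $\omega^n$. Until Section \ref{sec-conv}, the
letter $C$ denotes constants depending only on $n$.

\medskip\noindent{\bf Basic facts about the heat semigroup.}
Let $P_s=e^{s\Delta}$, with kernel $p_s$, and let
\[
G:=(1-\Delta)^{-1}=\int_0^\infty e^{-s}P_s\,ds .
\]
These operators preserve positivity and constants. If $\Ric(\omega)\ge-\omega$,
the following estimates hold:
\begin{gather}
P_s\big(d_\omega(x,\cdot)\big)(x)\le C(s^{1/2}+s),\label{H1}\\
|\nabla P_sh|^2\le e^{s}P_s|\nabla h|^2,\qquad
|\nabla P_sh|\le C(1+s^{-1/2})\|h\|_\infty,\label{H2}\\
\int_X\frac{|\nabla\sigma_s|^2}{\sigma_s}\,\omega^n\le C(1+s^{-1}),\label{H3}\\
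p_s(x,y)\le\frac{C\max(1,s^{-n})}{\Vol B(x,1)},\qquad
\Vol B(x,R)\le Ce^{CR}\Vol B(x,1).\label{H4}
\end{gather}
In \eqref{H3}, $(\sigma_s)_{s>0}$ is any positive solution of the heat equation
of total mass $1$, for instance $p_s(x,\cdot)$. Estimate \eqref{H1} comes from
the Laplacian comparison $\Delta d^2\le C(1+d)$. The bounds \eqref{H2} are the
Bakry--\'Emery gradient estimate and the reverse Poincar\'e inequality
\cite{B-G-L}. Estimate \eqref{H3} is the Li--Yau inequality \cite{Li-Ya}
integrated against $\sigma_s$. Finally \eqref{H4} follows from \cite{Li-Ya} and
the Bishop--Gromov theorem.

Let $0\le h\le1$, $L\ge1$ and $0<s_0<1$. We use \eqref{H1} outside $B(x,L)$,
and \eqref{H4} on $B(x,L)$ for $s\ge s_0$. This gives
\begin{equation}\label{Gsmall}
Gh(x)\le s_0+\frac CL+\frac{Cs_0^{-n}}{\Vol B(x,1)}\int_{B(x,L)}h\,\omega^n .
\end{equation}

\begin{lemma}\label{carl}
If $\Ric(\omega)\ge-\omega$, then for every smooth function $h$ we have
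\[
G\big(|\ddb Gh|^2\big)\le C\|h\|_\infty^2\quad\text{on }X .
\]
\end{lemma}

\begin{proof}
Assume $\|h\|_\infty=1$ and put $u=Gh$. Then $|u|\le1$ and
$|\Delta u|=|u-h|\le2$. By \eqref{H2}, $|\nabla u|\le C$. The Bochner formula
gives
\begin{align*}
|\ddb u|^2&\le\Delta|\nabla u|^2+|\nabla u|^2
-2\langle\nabla u,\nabla\Delta u\rangle\\
&=\Delta|\nabla u|^2+|\nabla u|^2+2(\Delta u)^2-2\Div(\Delta u\,\nabla u).
\end{align*}
Apply $G$. Since $G\Delta=G-1$, the first three terms give bounded functions. For
any vector field $\xi$, \eqref{H3} and the Cauchy--Schwarz inequality give
\[
|P_s\Div\xi\,|(x)=\Big|\int_X\langle\xi,\nabla p_s(x,\cdot)\rangle\,\omega^n\Big|
\le C(1+s^{-1/2})\|\xi\|_\infty .
\]
Hence $|G\Div\xi|\le C\|\xi\|_\infty$, which bounds the last term.
\end{proof}

For $W\in C^\infty(X)$, let $\Phi(W)$ be the unique K\"ahler potential $\varphi$
such that
\[
(\omega+\ddb\varphi)^n=e^{\varphi-W}\omega^n .
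\]
It exists by the Aubin--Yau theorem \cite{Aub,Yau}. It depends smoothly on $W$ by
the implicit function theorem.

\begin{proposition}\label{linear}
Assume $\Ric(\omega)\ge-\frac12\omega$ and $\ddb W\ge-\frac12\omega$. Then
\[
GW-C\|W\|_\infty^2\le\Phi(W)\le GW\quad\text{on }X .
\]
\end{proposition}

\begin{proof}
For $s\in[0,1]$ put $\varphi_s=\Phi(sW)$ and $\omega_s=\omega+\ddb\varphi_s$. Let
$\Delta_s$ and $G_s$ be the operators of $\omega_s$. Applying $\ddb$ to
\begin{equation}\label{logeq}
\log(\omega_s^n/\omega^n)=\varphi_s-sW
\end{equation}
we find
\[
\Ric(\omega_s)=-\omega_s+\big(\omega+\Ric(\omega)+s\,\ddb W\big)\ge-\omega_s .
\]
Differentiating \eqref{logeq} twice in $s$ we find
\[
(1-\Delta_s)\dot\varphi_s=W,\qquad
(1-\Delta_s)\ddot\varphi_s=-|\ddb\dot\varphi_s|_{\omega_s}^2 .
\]
Thus $\ddot\varphi_s=-G_s\big(|\ddb G_sW|^2_{\omega_s}\big)$. Lemma \ref{carl},
applied to the metric $\omega_s$, gives
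$-C\|W\|_\infty^2\le\ddot\varphi_s\le0$. Since $\varphi_0=0$ and
$\dot\varphi_0=GW$, Taylor's formula concludes the proof.
\end{proof}

\section{Quasi-plurisubharmonic approximation}
We first approximate on average. The equation used here is Berman's
regularization of the plurisubharmonic envelope \cite{Ber}.

\begin{lemma}\label{average}
For every $\eta>0$ there is $A=A(n,\eta)$ with the following property. Assume
$\Ric(\omega)\ge-\omega$, and let $f$ be smooth with $|f|\le1$ and
$|\nabla f|\le1$. Then there is a smooth function $u$ such that
\[
|u|\le1,\qquad\ddb u\ge-A\omega,\qquad\|Gu-Gf\|_\infty\le\eta .
\]
\end{lemma}

\begin{proof}
Let $\beta\ge2$ be large and put $\varepsilon=\beta^{-2}$. Let $v$ be the
solution of
\[
\omega_v^n=e^{\tau}\omega^n,\qquad\omega_v:=\omega+\ddb v>0,\qquad
\tau:=\beta(v-\varepsilon f).
\]
We take $u=v/\varepsilon$ and $A=\beta^2$. The maximum principle gives
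$|v|\le\varepsilon$, so $|u|\le1$ and $|\tau|\le2\beta\varepsilon\le1$.

Since $\log\det(I+B)\le\Tr B$, we have $\tau\le\Delta v$, that is
$(\beta-\Delta)u\le\beta f$. By \eqref{H1},
\[
u\le\int_0^\infty e^{-s}P_{s/\beta}f\,ds\le f+C_1\beta^{-1/2},\qquad C_1=C_1(n).
\]
So the function $q:=f+C_1\beta^{-1/2}-u$ satisfies $0\le q\le C$. We show that it
is small on average around each point $x$.

Put $\chi=\exp(-\kappa\,d_\omega(x,\cdot))$. By \eqref{H4} we can fix
$\kappa=\kappa(n)$ so that
\[
N:=\int_X\chi\,\omega^n\le C\Vol B(x,1).
\]
Set
\[
S=\sum_{j=0}^{n-1}\omega_v^j\wedge\omega^{n-1-j},\qquad
E=\int_X\chi\,i\partial v\wedge\bar\partial v\wedge S,\qquad
M=\int_X\chi\,\omega\wedge S .
\]
We have $i\partial\chi\wedge\bar\partial\chi\le\kappa^2\chi^2\omega$ almost
everywhere. So for a bounded function $a$ and a form $0\le S'\le S$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
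\Big|\int_Xa\,i\partial\chi\wedge\bar\partial v\wedge S'\Big|
\le\kappa\,\|a\|_\infty\sqrt{EM}.
\end{equation}
We use the two identities
\[
\ddb v\wedge S=(e^\tau-1)\,\omega^n,\qquad
\omega\wedge S-n\,\omega^n=\ddb v\wedge S_1,
\]
where $S_1=\sum_{0\le k<j\le n-1}\omega_v^k\wedge\omega^{n-1-k}$ is closed and
$0\le S_1\le nS$. Multiply the first by $\chi v$ and the second by $\chi$, and
integrate by parts. By \eqref{CS},
\[
E\le4\beta\varepsilon^2N+\varepsilon\kappa\sqrt{EM},\qquad
M\le nN+n\kappa\sqrt{EM}.
\]
Hence $E\le8\beta\varepsilon^2N+\varepsilon^2\kappa^2M$ and
$M\le2nN+n^2\kappa^2E$. For $\beta\ge\beta(n)$ this yields
\[
M\le CN,\qquad E\le C\beta\varepsilon^2N .
\]
Now multiply the first identity by $\chi$ and use \eqref{CS} again:
\[
\Big|\int_X\chi\,(e^\tau-1)\,\omega^n\Big|\le C\beta^{1/2}\varepsilon N .
\]
Since $|e^\tau-1-\tau|\le4\beta^2\varepsilon^2$ and
$\tau=\beta\varepsilon(u-f)$, we obtain
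\[
\Big|\int_X\chi\,(u-f)\,\omega^n\Big|\le C(\beta^{-1/2}+\beta\varepsilon)N
\le C\beta^{-1/2}N .
\]
As $q\ge0$, it follows that
$\int_{B(x,L)}q\,\omega^n\le Ce^{\kappa L}\beta^{-1/2}\Vol B(x,1)$. Then
\eqref{Gsmall} gives
\[
|Gu-Gf|(x)\le Gq(x)+C_1\beta^{-1/2}
\le C\big(s_0+L^{-1}+s_0^{-n}e^{\kappa L}\beta^{-1/2}\big).
\]
We choose $s_0$ and $L$, and then $\beta$, in terms of $n$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hess}]
Replace $\omega$ by $2r^{-2}\omega$ and $F$ by $\sqrt2F/r$. Then
$\Ric(\omega)\ge-\frac12\omega$, and we need a smooth function $U$ with
$|U-F|\le C$ and $\ddb U\ge-C\omega$.

\smallskip\noindent{\bf (A) Bounded functions.}
We claim that there is $c=c(n)$ such that, for each $R\ge1$, every $2$-Lipschitz
function $f$ with $|f|\le2R$ is within $c$ of a smooth function $w$ with
$\ddb w\ge-A(n,R)\,\omega$. The point is that $c$ does not depend on $R$.

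After changing $f$ by at most $1$, we may assume that it is smooth, with
$|f|\le3R$ and $|\nabla f|\le3$. Apply Lemma \ref{average} to $f/3R$ with
$\eta=1/3R$, and let $u$ be the resulting function. For $\delta=\delta(n,R)$
small, Proposition \ref{linear} applies to $W=\delta u$. The function
$w=3R\,\Phi(\delta u)/\delta$ satisfies
\[
\ddb w\ge-\frac{3R}\delta\,\omega,\qquad|w-Gf|\le1+3RC\delta\le2 .
\]
Since $|Gf-f|\le C$ by \eqref{H1}, the claim follows.

\smallskip\noindent{\bf (B) Gluing.}
Fix $R=2c+2$. For $k\in\Z$, let $w_k$ be the approximation given by (A) of
\[
f_k=2\max\big(\min(F-k,0),-R\big).
\]
Define
\[
U(z)=\max\{k+w_k(z)\ :\ k\in\Z,\ k<F(z)+R\}.
\]
For every admissible $k$ we have $k+f_k=F-|F-k|$. Hence
\[
F-c-1\le U\le F+c .
\]
An admissible index with $|F(z)-k|>R-\frac12$ gives a value below
$F(z)-c-\frac32$, so it does not realize the maximum. Therefore, near each point,
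$U$ is the maximum of a fixed finite family of the functions $k+w_k$. Thus $U$ is
continuous and $\ddb U\ge-A(n,R)\,\omega$. By Richberg's theorem \cite{Ric} we can
make $U$ smooth, with arbitrarily small loss in both inequalities.
\end{proof}

The theorem has a simple geometric meaning. Lott \cite{Lot} characterized
non-negative bisectional curvature by a sharp mean square inequality for
holomorphic discs. An inequality of the same kind holds under non-negative Ricci
curvature.

\begin{corollary}
If $\Ric(\omega)\ge0$, every holomorphic map $\gamma$ from the closed unit disc
to $X$ satisfies
\[
\int_0^{2\pi}d_\omega\big(\gamma(0),\gamma(e^{i\vartheta})\big)\,d\vartheta
\le C\Big(\int_{|\zeta|<1}\log\frac1{|\zeta|}\;\gamma^*\omega\Big)^{1/2}.
\]
\end{corollary}

\begin{proof}
Let $I$ be the integral on the right and take $F=-d_\omega(\gamma(0),\cdot)$.
Jensen's formula for $F_r\circ\gamma$ bounds the left side by $C(r+I/r)$ for
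every $r>0$. We then minimize in $r$.
\end{proof}

\section{Stability of the distance}
Let $F$ be a smooth function on $X$ with $|\nabla F|_{\omega'}\le1$, and put
$h=F\circ f$. Inequality \eqref{dom} implies
\begin{equation}\label{grad}
i\partial h\wedge\bar\partial h\le\omega+\ddb\varphi .
\end{equation}
We will show that $h$ is uniformly close to its heat regularization on
$(Z,\omega)$, and that this regularization is almost $1$-Lipschitz. In this
section $P_s$ and $\Delta$ refer to $(Z,\omega)$.

\begin{lemma}\label{pointwise}
Assume \eqref{dom} and $\Ric(\omega')\ge-\omega'$. Then for $0<\rho\le1$ and
$s>0$,
\[
|h-P_sh|\le C\rho+\frac C\rho\big(s+|P_s\varphi-\varphi|\big)
\quad\text{on }Z .
\]
\end{lemma}

\begin{proof}
Let $F_\rho$ be given by Theorem \ref{hess}, with constant $C_0$. By \eqref{dom},
the function $u=F_\rho\circ f+C_0\varphi/\rho$ satisfies
$\ddb u\ge-C_0\,\omega/\rho$. Hence $\Delta u\ge-nC_0/\rho$ and
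$u\le P_su+nC_0s/\rho$. Since $|F_\rho\circ f-h|\le C_0\rho$, this bounds
$h-P_sh$ from above. For the lower bound, replace $F$ by $-F$.
\end{proof}

Taking the trace of \eqref{grad} would lose a factor $\sqrt n$ in the Lipschitz
constant. We avoid this by testing \eqref{grad} on a vector field transported by
the heat flow. The exceptional set $E$ in the next lemma is needed only for
Theorem \ref{nef}.

\begin{lemma}\label{lip}
Assume $\Ric(\omega)\ge-k\omega$ with $0\le k\le1$. Let $\varphi$ be smooth, with
$\omega+\ddb\varphi\ge0$ and $\Osc\varphi\le\varepsilon\le1$. Let $h$ be any
smooth function satisfying \eqref{grad} outside a Borel set $E$. Then the function
$\bar h=2\int_{1/2}^1P_sh\,ds$ satisfies
\[
|\nabla\bar h|\le1+C(k+\varepsilon^{1/2})
+C\sup_{1/2\le s\le1}\big\|P_s({\bf 1}_E|\nabla h|)\big\|_\infty .
\]
\end{lemma}

\begin{proof}
All integrals over $Z$ are taken against $\omega^n$. Let $\sigma_0>0$ be a smooth
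probability density and let $V_0$ be a smooth real $1$-form with $|V_0|\le1$. It
suffices to bound $\int\langle d\bar h,V_0\rangle\,\sigma_0$ independently of
these choices.

Put $\sigma_s=P_s\sigma_0$. Let $\sigma_sV_s$ be the solution of the Hodge heat
equation on $1$-forms with initial value $\sigma_0V_0$. The Hodge heat semigroup
is self-adjoint and commutes with $d$, so
\begin{equation}\label{dual}
\int\langle dP_sh,V_0\rangle\,\sigma_0=\int\langle dh,V_s\rangle\,\sigma_s .
\end{equation}
By the Weitzenb\"ock formula,
$(\partial_s-\Delta-2\nabla_{\nabla\log\sigma})V=-\Ric(V)$, where $\Delta$ is the
rough Laplacian and $\Ric$ is the Riemannian Ricci tensor. Hence
\[
(\partial_s-\Delta-2\nabla_{\nabla\log\sigma})|V|^2\le-2|\nabla V|^2+k|V|^2 .
\]
The maximum principle gives $|V_s|^2\le e^{ks}$. The left side is equal to
$\sigma^{-1}(\partial_s-\Delta)(\sigma|V|^2)$, so integration gives
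\begin{equation}\label{V}
\int_0^1\!\!\int|\nabla V_s|^2\,\sigma_s\,ds\le C .
\end{equation}
We may assume $0\le\varphi\le\varepsilon$. Since $\Delta\varphi\ge-n$,
\[
\frac d{ds}\int\varphi^2\sigma_s=\int\Delta(\varphi^2)\,\sigma_s
\ge2\int|\nabla\varphi|^2\sigma_s-2n\varepsilon .
\]
Therefore
\begin{equation}\label{phi}
\int_0^1\!\!\int|\nabla\varphi|^2\,\sigma_s\,ds\le C\varepsilon .
\end{equation}

Let $v^j=g^{j\bar l}V_{\bar l}$, so that
$\langle dh,V\rangle=\operatorname{Re}(h_jv^j)$. By \eqref{grad},
\[
{\bf 1}_{Z\smallsetminus E}\,\langle dh,V\rangle^2
\le|V|^2+\varphi_{j\bar l}\,v^j\overline{v^l}\quad\text{on }Z .
\]
One integration by parts gives
\[
\int\varphi_{j\bar l}\,v^j\overline{v^l}\,\sigma
\le C\int|\nabla\varphi|\,\big(|\nabla V|+|\nabla\log\sigma|\big)\,\sigma .
\]
By \eqref{H3}, \eqref{V} and \eqref{phi}, the average of the right side over
$s\in[\frac12,1]$ is at most $C\varepsilon^{1/2}$. The Cauchy--Schwarz inequality
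now gives
\[
2\int_{1/2}^1\int_{Z\smallsetminus E}\langle dh,V_s\rangle\,\sigma_s\,ds
\le\big(e^k+C\varepsilon^{1/2}\big)^{1/2}.
\]
The integral over $E$ is at most $C\int P_s({\bf 1}_E|\nabla h|)\,\sigma_0$. We
conclude by \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $d_{\omega'}(f(x),\cdot)$ is a uniform limit of smooth functions $F$
with $|\nabla F|_{\omega'}\le1$. For (A) and (B) it therefore suffices to bound
$h(y)-h(x)$, where $h=F\circ f$.

\smallskip\noindent{\bf Proof of (A).}
Put $r=\varepsilon^{1/4}$. Divide $\omega$, $\omega'$ and $\varphi$ by $r^2$, and
$F$ by $r$. The rescaled metrics have Ricci curvature at least $-r^2$, and the
rescaled potential has oscillation at most $\varepsilon^{1/2}$. Apply Lemma
\ref{pointwise} with $\rho=1$ and Lemma \ref{lip} with $E=\emptyset$. In the
original scale we obtain a function $\bar h$ such that
\[
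|h-\bar h|\le C\varepsilon^{1/4},\qquad|\nabla\bar h|\le1+C\varepsilon^{1/4}.
\]
This proves (A).

\smallskip\noindent{\bf Proof of (B).}
Let $0<d\le1$ and $0<s\le d^2$. By \eqref{H1} and the concavity of $m$, we have
$|P_s\varphi-\varphi|\le Cm(d)$. Put $\bar h=d^{-2}\int_0^{d^2}P_sh\,ds$. Lemma
\ref{pointwise}, with $\rho=\min(1,d+m(d)^{1/2})$, gives
\[
|h-\bar h|\le C\big(d+m(d)^{1/2}+m(d)\big).
\]
The trace of \eqref{grad} gives $|\nabla h|^2\le n+\Delta\varphi$. By \eqref{H2},
$|\nabla P_sh|^2\le e\,(n+\partial_sP_s\varphi)$. Averaging in $s$, we get
$|\nabla\bar h|^2\le C(1+m(d)/d^2)$. These two bounds prove (B).

\smallskip\noindent{\bf Proof of (C).}
The estimate on distances follows by applying (A) in both directions. For the
measures, assume $-\varepsilon\le\varphi\le0$. Let $F$ be $1$-Lipschitz for
$\omega$, and let $F_r$ be given by Theorem \ref{hess} with
$r=\varepsilon^{1/2}$. Then
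\[
\int_XF_r\,(\omega'^n-\omega^n)
=\sum_{j=0}^{n-1}\int_X\varphi\,\ddb F_r\wedge\omega'^j\wedge\omega^{n-1-j}
\le\frac{C\varepsilon}r\int_X\omega^n .
\]
Hence $\int F\,d\mu'-\int F\,d\mu\le C\varepsilon^{1/2}$. The same holds for $-F$.
\end{proof}

\section{Convergence of collapsing solutions}\label{sec-conv}
From now on constants may depend on the fixed data. We begin with a statement
which does not involve a fibration.

\begin{proposition}\label{unif}
Let $\omega_j=\theta+\kappa_j+\ddb\varphi_j$ be K\"ahler metrics on $X$ with
$\Ric(\omega_j)\ge-K\omega_j$. Here $\theta$ is a smooth closed real
$(1,1)$-form and the $\kappa_j$ are K\"ahler forms tending uniformly to $0$.
Assume that $\varphi_j$ converges uniformly.

\smallskip\noindent{\bf (A)} The distances $d_{\omega_j}$ converge uniformly to a
continuous pseudo-distance $d_\infty$ on $X$.

\smallskip\noindent{\bf (B)} If $g:Z\to X$ is a holomorphic map from a K\"ahler
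manifold and $g^*\theta=0$, then $g(Z)$ has diameter zero for $d_\infty$.
\end{proposition}

\begin{proof}
After rescaling we may assume $K=1$. Write $d_j=d_{\omega_j}$.

(A) For each $k$ there is $j(k)\ge k$ such that $\kappa_j\le\kappa_k$ for
$j\ge j(k)$. For such $j$,
\begin{equation}\label{order}
\omega_j\le\omega_k+\ddb(\varphi_j-\varphi_k).
\end{equation}
For large $k$, Theorem \ref{main}\,(A) gives
\begin{equation}\label{mono}
d_j\le d_k+\eta_k(1+d_k)\quad\text{for }j\ge j(k),\qquad\text{with }\eta_k\to0 .
\end{equation}
So the $d_j$ are uniformly bounded and $\limsup d_j\le\liminf d_k$. Thus they
converge pointwise to a pseudo-distance $d_\infty$. By \eqref{mono} and the
triangle inequality, for $k$ large and $j\ge j(k)$,
\[
|d_j(x,y)-d_j(x',y')|\le2d_k(x,x')+2d_k(y,y')+2\eta_k .
\]
Hence $d_\infty$ is continuous and the convergence is uniform.

(B) The limit of $\varphi_j\circ g$ is plurisubharmonic on $Z$, hence constant. So
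$\Osc(\varphi_j\circ g)\to0$. Fix a K\"ahler metric $\omega_Z$ with
$\Ric(\omega_Z)\ge-\omega_Z$. For any $A\ge1$ and all large $j$,
\[
g^*(A\omega_j)\le\omega_Z+\ddb(A\varphi_j\circ g).
\]
Theorem \ref{main}\,(A) gives
$A^{1/2}d_\infty(g(x),g(y))\le d_{\omega_Z}(x,y)$. We let $A\to\infty$.
\end{proof}

We will use two known facts on a normal compact K\"ahler space $(Y,\omega_Y)$ of
dimension $m$. Both are stated in the references on a resolution of $Y$.
\begin{enumerate}
\item[(i)] Every $\omega_Y$-plurisubharmonic function is a decreasing limit of
continuous ones. This is due to Cho--Choi \cite{Ch-Ch}, and to
Coman--Guedj--Zeriahi \cite{C-G-Z} for Hodge classes.
\item[(ii)] For a given measure $\nu$ and $\lambda\ge0$, the equation
$(\omega_Y+\ddb\psi)^m=e^{\lambda\psi}\nu$ has at most one bounded solution, up to
an additive constant if $\lambda=0$ \cite[Theorem 4.2]{De-Pa}.
\end{enumerate}

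\begin{proof}[Proof of Theorem \ref{collapse}]
Write $\mu_t=\omega_t^n/V_t$ and $f_0=\lim f_t$.

\smallskip\noindent{\bf (A) Uniform bounds.}
If $\lambda=0$, Theorem \ref{DP} gives $|\varphi_t|\le C$. If $\lambda>0$, let
$\psi_t$ be the solution with the same $f_t$ and $\lambda=0$. We have
$\varphi_t\le0$ at a maximum point of $\varphi_t-\psi_t$, and $\varphi_t\ge0$ at a
minimum point. So $|\varphi_t|\le\Osc\psi_t\le C$.

The Schwarz lemma, recalled in Appendix A, then gives
\begin{equation}\label{schwarz}
\omega_t\ge c\,\pi^*\omega_Y,\qquad c>0 .
\end{equation}
Hence $\Ric(\omega_t)\ge-K'\omega_t$ for a uniform $K'$. We also have
$\omega_t\le C\omega_X+\ddb\varphi_t$. After a fixed rescaling, Theorem
\ref{main}\,(B) with a constant modulus shows that $\diam(X,\omega_t)\le C$.

By \eqref{H4}, every continuous function $u$ with $\omega_t+\ddb u\ge0$ therefore
satisfies
\begin{equation}\label{mean}
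u\le P_su+ns\le Cs^{-n}\int_X|u|\,d\mu_t+ns,\qquad0<s\le1,
\end{equation}
where $P_s$ is the heat semigroup of $\omega_t$.

\smallskip\noindent{\bf (B) Uniform convergence along subsequences.}
Suppose that $\varphi_t\to\psi$ in $L^1$ along a sequence $t\to0$, with $\psi$
bounded and $\pi^*\omega_Y$-plurisubharmonic. The fibers are connected and $Y$ is
normal, so $\psi$ comes from an $\omega_Y$-plurisubharmonic function on $Y$. By
(i) there are continuous $\pi^*\omega_Y$-plurisubharmonic functions
$u_l\downarrow\psi$.

Hartogs' lemma gives $\limsup_t\sup_X(\varphi_t-u_l)\le0$. In the other
direction, \eqref{mean} applies to $u_l-\varphi_t$. Hence
\[
\limsup_t\|\varphi_t-u_l\|_\infty
\le Cs^{-n}\int_X(u_l-\psi)\,e^{\lambda\psi}f_0\,\omega_X^n+ns .
\]
Letting $l\to\infty$ and then $s\to0$, we see that the sequence $\varphi_t$ is
uniformly Cauchy.

\smallskip\noindent{\bf (C) Identification of the limit.}
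Put $\Theta=\pi^*\omega_Y+\ddb\psi$. Let $\chi$ be a smooth function on $Y$, so
that $\pm\ddb\chi\le C_\chi\,\omega_Y$. Integration by parts gives
\begin{multline*}
\int_X\pi^*\chi\,\big(\omega_t^n-(\Theta+t\omega_X)^n\big)\\
=\sum_{j=0}^{n-1}\int_X(\varphi_t-\psi)\,\pi^*\ddb\chi\wedge\omega_t^j
\wedge(\Theta+t\omega_X)^{n-1-j}.
\end{multline*}
The right side is at most $nC_\chi\|\varphi_t-\psi\|_\infty V_t$ in absolute
value.

Let $m=\dim Y$. Since $\Theta^k=0$ for $k>m$, the measures
$(\Theta+t\omega_X)^n/V_t$ converge to a positive multiple of
$\Theta^m\wedge\omega_X^{n-m}$. This measure puts no mass on proper analytic
subsets, and all general fibers have the same $\omega_X$-volume. Pushing forward
by $\pi$, we obtain
\[
(\omega_Y+\ddb\psi)^m
=\Big(\int_Y\omega_Y^m\Big)\,e^{\lambda\psi}\,\pi_*(f_0\,\omega_X^n).
\]
If $\lambda=0$ we also have $\sup\psi=0$. By (ii), $\psi$ does not depend on the
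sequence. So the whole family $\varphi_t$ converges uniformly.

\smallskip\noindent{\bf (D) The limit distance.}
Proposition \ref{unif}\,(A) applies to every sequence $t\to0$. Hence
$d_{\omega_t}$ converges uniformly to a continuous pseudo-distance $d_\infty$.
Each irreducible component of a fiber has a K\"ahler resolution, so it has
diameter zero by Proposition \ref{unif}\,(B). The fibers are connected, so
$d_\infty$ descends to a continuous pseudo-distance $d$ on $Y$. By
\eqref{schwarz}, $d$ separates points. A continuous distance on a compact space
induces its topology, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLT}]
Let $\pi:X\to Y$ be the given map and take $\omega_X=\omega_0$.

If $T<\infty$, choose a volume form $\Omega$ of mass $1$ with
$\omega_0-T\Ric(\Omega)=\pi^*\omega_Y$. Put $s=(T-t)/t$ and
$\tilde\omega_s=(T/t)\,\omega(t)$. Then \eqref{LT} becomes
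\[
\tilde\omega_s=\theta_s+\ddb\varphi_s,\qquad
\varphi_s:=T\log\frac{\tilde\omega_s^n}{V_s\,\Omega},
\]
and $\Ric(\tilde\omega_s)\ge-\tilde\omega_s/T$. This is \eqref{MA} with
$\lambda=1/T$.

If $T=\infty$, choose $\Omega$ of mass $1$ with $-\Ric(\Omega)=\pi^*\omega_Y$. Put
$s=1/t$ and $\tilde\omega_s=\omega(t)/t$. We get \eqref{MA} with $\lambda=1$. In
both cases Theorem \ref{collapse} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nef}]
{\bf Proof of (A).}
Let $D=\diam(X,\omega)$. The Green function of $\omega$ with respect to $\mu$ is
bounded below by $-C(n)D^2$ \cite{Ba-Ma}. So an $\omega$-plurisubharmonic function
of mean zero is at most $C(n)D^2$, and its $L^1$-norm is at most twice this bound.
Hence $w([\omega])\le C(n)D^2$.

Conversely, take $x,y$ at distance $D$. Apply Theorem \ref{hess}, with constant
$C_0$, to $F=d_\omega(x,\cdot)$ and $r=D/(16C_0)$. The function $rF_r/C_0$ is
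$\omega$-plurisubharmonic. Its values on $B(y,D/4)$ exceed its values on
$B(x,D/4)$ by at least $c(n)D^2$. Both balls have measure at least $4^{-2n}$, by
the Bishop--Gromov theorem. Hence $w([\omega])\ge c(n)D^2$.

Adding $\kappa_j$ to the currents of $\alpha$ shows that
$w(\alpha+[\kappa_j])\ge w(\alpha)$. The $L^1$-compactness of normalized
quasi-plurisubharmonic functions gives $\limsup w(\alpha+[\kappa_j])\le w(\alpha)$.
So $w([\omega_j])\to w(\alpha)$, which is zero exactly when $\alpha$ contains only
one closed positive current.

\smallskip\noindent{\bf Proof of (B).}
Write $\omega_j=\theta+\kappa_j+\ddb\varphi_j$, with $\varphi_j$ convergent in
$L^1(\mu)$, and put $d_j=d_{\omega_j}$. The diameters are bounded by (A). For
$j\ge j(k)$ we have \eqref{order}, and $\varphi=\varphi_j-\varphi_k$ satisfies
$\|\varphi\|_{L^1(\mu)}\le\delta_k$ with $\delta_k\to0$.

Fix $r\in(0,1)$ and $0<\varepsilon\le r^2/3$. For $k$ large, \eqref{mean} gives
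$\varphi\le\varepsilon$. Let $\chi\ge-2\varepsilon$ be a smooth convex function
with $0\le\chi'\le1$, equal to the identity on $[-\varepsilon,\infty)$. Then
$\chi(\varphi)$ is $\omega_k$-plurisubharmonic and has oscillation at most
$3\varepsilon$. It agrees with $\varphi$ outside the closed set
$E=\{\varphi\le-\varepsilon\}$, and $\mu(E)\le\delta_k/\varepsilon$.

Let $h$ be smooth with $|\nabla h|_{\omega_j}\le1$. The trace of \eqref{order}
gives $\int|\nabla h|^2_{\omega_k}d\mu\le n$. Apply Lemma \ref{lip} to the metric
$r^{-2}\omega_k$, the potential $r^{-2}\chi(\varphi)$ and the function $h/r$, and
bound the last term by \eqref{H4}. We obtain a function $\bar h$ with
\[
|\nabla\bar h|_{\omega_k}\le1+C\,\frac{\varepsilon^{1/2}}r
+C_r\Big(\frac{\delta_k}\varepsilon\Big)^{1/2},\qquad
\|h-\bar h\|_{L^2(\mu)}\le r\sqrt n .
\]
The second bound follows from $\|h-P_sh\|_2\le s^{1/2}\|\nabla h\|_2$. Choosing
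$r$, $\varepsilon$ and $k$ in this order, we see that
\[
\iint\big(|h(x)-h(y)|-d_k(x,y)\big)_+\,d\mu(x)\,d\mu(y)\longrightarrow0
\]
as $k\to\infty$, uniformly in $j\ge j(k)$ and in $h$. By approximation this holds
for all $1$-Lipschitz functions $h$ of $(X,d_j)$.

Given $\eta>0$, the space $(X,d_j)$ has an $\eta$-net whose cardinality is bounded
independently of $j$. With $p$ running over this net,
\[
d_j(x,y)\le\max_p|d_j(p,x)-d_j(p,y)|+2\eta .
\]
Hence $\sup_{j\ge j(k)}\iint(d_j-d_k)_+\to0$. It follows that the numbers
$a_j=\iint d_j$ converge. Since
\[
\iint|d_j-d_k|=2\iint(d_j-d_k)_++a_k-a_j ,
\]
the sequence $d_j$ is Cauchy in $L^1(\mu\otimes\mu)$.

So all subsequential measured Gromov--Hausdorff limits have the same distributions
of distance matrices. Their measures have full support, by the Bishop--Gromov
theorem. By Gromov's reconstruction theorem \cite[Chapter $3\frac12$]{Gro} they
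are isomorphic, and the sequence converges. Two sequences with the same weak limit
$\Theta$ can be interlaced, so the limit depends only on $\Theta$.
\end{proof}

\section{Appendix}
{\bf Appendix A. Proof of the estimate \eqref{schwarz}.}
This is the usual argument, as in \cite{Tos}. The space $Y$ is covered by finitely
many local embeddings in which $\omega_Y$ is the restriction of a K\"ahler metric
with bounded bisectional curvature. Put $u=\Tr_{\omega_t}\pi^*\omega_Y$. By the
Chern--Lu formula and \eqref{MA}, there is a constant $B$ such that
\[
\Delta_{\omega_t}\log u\ge-K-Bu\qquad\text{where }u>0 .
\]
Moreover $\Delta_{\omega_t}\varphi_t=n-\Tr_{\omega_t}\theta_t\le n-u$. Hence
\[
\Delta_{\omega_t}\big(\log u-(B+1)\varphi_t\big)\ge u-K-n(B+1).
\]
Since $\varphi_t$ is uniformly bounded, the maximum principle gives $u\le C$.

\medskip\noindent{\bf Appendix B. Relation with other works.}
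The result closest to Theorem \ref{main} is the geometric stability theorem of
Guo--Song--Sturm \cite[Corollary 1.1]{G-S-S1}. It concerns two metrics in a fixed
K\"ahler class, with Ricci curvature bounded below and volume densities bounded in
$L^p$. It says that their distances are uniformly close when their volume forms are
close in $L^1$. The proof passes from most pairs of points to all pairs by
comparison with a fixed background metric, so the modulus depends on that metric.
Combined with Ko{\l}odziej's stability theorem, Theorem \ref{main}\,(C) contains
this statement, and it remains uniform when the class or the complex structure
degenerates. It does not contain the one-sided estimate of \cite{G-S-S1}, which
requires a Ricci bound on only one metric.

Without curvature assumptions, Y.~Li \cite{Li} deduced H\"older distances from
H\"older potentials. This was extended to Dini type moduli in \cite{G-G-Z} and to
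normal spaces in \cite{G-S-S2}. Theorem \ref{main}\,(B) allows any modulus. For a
constant modulus it is a diameter bound of the type found in \cite{F-G-S,G-G-Z}.
The use of the trace of \eqref{grad} to bound distances on average goes back to
\cite{D-P-S}. The bound $|V_s|^2\le e^{ks}$ in Lemma \ref{lip} is the classical
domination of the Hodge heat semigroup \cite{H-S-U}. In the non-collapsed case,
local complex analytic information under a Ricci lower bound is provided by the
holomorphic charts of Liu--Sz\'ekelyhidi \cite{Li-Sz}. We do not use such charts.

Several cases of Theorem \ref{collapse} and Corollary \ref{corLT} were known by
other methods. For Ricci-flat metrics on projective manifolds, the convergence is
due to Song--Tian--Zhang \cite{S-T-Z} and the homeomorphism with the base to
Sz\'ekelyhidi \cite{Sze}. For semi-ample canonical bundles see
\cite{S-T-Z,L-T-Z}. For $T<\infty$ on projective manifolds, La Nave--Tian--Zhang
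\cite{LN-T-Z} treated the birational case. Y.~Zhang and Z.~Zhang \cite{Zh-Zh}
proved weak convergence in the collapsing case, and metric convergence under
additional assumptions on the fibration. We know of no earlier proof of finite time
collapse for an arbitrary singular base and arbitrary singular fibers. In Theorem
\ref{nef}\,(A), the use of small diameter to prove uniqueness of the current comes
from Sibony--Soldatenkov--Verbitsky \cite{S-S-V}. The equivalence was proved for K3
surfaces by Fu--Ouyang \cite{Fu-Ou}.

We do not claim that the exponent $1/4$ is optimal. Corollary \ref{corLT} gives the
existence and the topology of the limit. It says nothing about the smooth
convergence on the regular part which is also expected in \cite{La-Ti}.

\end{document}
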